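\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\ctp}{\mathbin{\widehat{\otimes}}}
\newcommand{\ad}{\operatorname{ad}}
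\newcommand{\re}{\operatorname{Re}}

\title{Homology of Casselman--Wallach representations\\ is Hausdorff for every reductive subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a Casselman--Wallach representation of a real reductive group $G$, and let $H<G$ be any reductive Nash subgroup. We first prove that the complex computing the Lie algebra homology of $\h$ with coefficients in $\pi$ splits topologically, and so does the relative complex. Thus $\h\pi$ is closed in $\pi$, and all Schwartz homologies of $H$ with coefficients in $\pi$ are Hausdorff. We assume neither sphericity nor finiteness of multiplicities. We then prove an analog of the Casselman--Wallach theorem for these homologies, viewed as modules over $U(\g)^H$. Hausdorffness extends to reductive subgroups multiplied by the unipotent radical of a parabolic subgroup. We show that it fails for a certain unipotent subgroup.
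\end{abstract}

\tableofcontents

\section{Introduction}

We work with Nash (smooth semi-algebraic) groups, and all subgroups are assumed to be Nash. As in \cite{AG08}, $\Sc(M,E)$ and $\G(M,E)$ stand for Schwartz and generalized Schwartz sections of a bundle $E$ over $M$. For a representation $V$ of $H$ and a compact subgroup $L<H$, we write $C(\h,L;V)$ for the complex that computes the relative Lie algebra homology $H_*(\h,L;V)$. Trivial $L$ gives $H_*(\h,V)$, and maximal $L$ gives the Schwartz homology of \cite{CS}.

Aizenbud and Gourevitch \cite{AG10} proved a relative de-Rham theorem for Schwartz functions. From it they computed $H^i(\h,\G(M,E))$ for transitive actions, under topological assumptions. They proposed to go on to actions with several orbits, since these govern intertwining operators between induced representations. Their arguments use the fact that the de-Rham complexes are \emph{admissible}, i.e.\ that the differentials have closed images. For non-transitive actions this is a basic difficulty. If it fails, the homology is not Hausdorff and is not detected by continuous cocycles.

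Admissibility is automatic when the homology is finite dimensional. Finiteness for actions with finitely many orbits is studied in \cite{AGKL} (see its erratum and the example in \cite{Tau}) and in \cite{BC}. Beyond this, admissibility has been proved in particular situations:
\begin{itemize}
\item for relative de-Rham complexes of Nash submersions \cite{AC};
\item for the mirabolic nilradical \cite{AGS};
\item for nilradicals of parabolic subgroups, as conjectured by Casselman: see \cite{HT,LLY} for minimal parabolic subgroups, \cite{WZ} for general linear groups, and Xiao--Yu \cite{XY} for the general case;
\item for a member of a dual pair acting in the Weil representation, by Geng--Xue \cite{GX}.
\end{itemize}
We prove it for all reductive subgroups and all representations.

\begin{theorem}\label{A}
Let $H<G$ be reductive Nash groups and let $L<H$ be compact. Let $\pi$ and $\sigma$ be Casselman--Wallach representations of $G$ and $H$. Let $d$ be the differential of $C(\h,L;\pi\ctp\sigma)$. Then there is a continuous linear operator $h$ on this complex such that
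$$dhd=d.$$
In particular the complex is admissible, and all the spaces $H_i(\h,L;\pi\ctp\sigma)$ are nuclear Fr\'echet spaces.
\end{theorem}

To our knowledge this is new already in degree $0$, where it gives that $\h\pi$ is closed in $\pi$. In general the homology is infinite dimensional, and the centralizer of $H$ in $G$ may be finite. So one cannot obtain Hausdorffness by showing that the homology is a Casselman--Wallach representation of a second group, as is done in \cite{WZ,XY,GX}. However, the algebra $U(\g)^H$ always acts on the homology, and it can replace such a group.

\begin{theorem}\label{B}
Let $L<H<G$ be as above and let $\pi,\pi'$ be Casselman--Wallach representations of $G$. The continuous $U(\g)^H$-linear maps
$$H_i(\h,L;\pi)\to H_j(\h,L;\pi')$$
form a finite dimensional space. The image of each of them is closed and complemented.
\end{theorem}

For trivial $H$ this is the closed image property of Casselman and Wallach. Our method also allows a unipotent radical. Let $z\in\g$ generate a one-dimensional split Nash torus, let $M$ be its centralizer, and let $\n$ be the sum of the positive eigenspaces of $\ad z$. Thus $\m\oplus\n$ is a parabolic subalgebra.

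\begin{theorem}\label{P}
Let $H<M$ be reductive, $L<H$ compact and $\q=\h\oplus\n$. Let $\pi,\sigma$ be Casselman--Wallach representations of $G$ and $H$, with $\n$ acting trivially on $\sigma$. Then $H_i(\q,L;\pi\ctp\sigma)$ is Hausdorff for all $i$.
\end{theorem}

The Hausdorffness results for dual pairs and for nilradicals of real parabolic subgroups are special cases of Theorems \ref{A} and \ref{P}, and we do not use them. Some hypothesis on the subgroup is necessary.

\begin{theorem}\label{D}
There is a unipotent subgroup $U$ of the metaplectic group $Mp_{16}(\R)$ such that $H_0(\fu,\Sc(\R^8))$ is not Hausdorff. Here $\Sc(\R^8)$ is the Weil representation.
\end{theorem}

The proof of Theorem \ref{A} uses no decomposition into orbits. The differential $d$ commutes with $U(\g)^H$ and with all operators homotopic to zero. Out of these we build an operator $\E$ which acts on \emph{operators} on the complex and has compact resolvent. The equation $dhd=d$ is then solved by the Riesz theory of this resolvent. The resolvent is compact for a geometric reason. The norm of a non-zero nilpotent element of $\h^\perp$ can always be changed, either by $H$ or by the Hamiltonian flow of an $H$-invariant polynomial.

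Gaining positivity by conjugation with a weight is a well known idea. It underlies Witten's deformation \cite{Wit}, Melrose's radial estimates \cite{Mel} and the escape functions of \cite{FS}. It was applied to Koszul complexes of Anosov actions in \cite{GGHW}. There the complex itself is Fredholm, while our complexes in general are not.

\subsection{Structure of the paper}

Section \ref{Prel} collects the known results that we use.

In section \ref{Crit} we prove an abstract criterion for solvability of the equation $\delta h\delta=\delta$.

In section \ref{Split} we verify this criterion for our complexes and deduce Theorems \ref{A} and \ref{P}. The geometric input is in subsection \ref{Geom} and the main estimate is in subsection \ref{Est}.

In section \ref{CW} we prove Theorem \ref{B}.

Section \ref{Appl} contains applications to generalized Schwartz sections, and some open questions.

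Appendix \ref{App} contains the proof of Theorem \ref{D}.

\section{Preliminaries}\label{Prel}

Representations and enveloping algebras are complex.

\subsection{Reductive Nash groups and homology}

A Nash group is \textbf{reductive} if it has a completely reducible Nash representation with finite kernel \cite{Sun}. Finite covers of real reductive algebraic groups are examples. Let $H<G$ be reductive and $L<H$ compact. By \cite{Mos} and conjugacy of maximal compact subgroups, $G$ has such a representation in which $G$ and $H$ are stable under transposition and $L$ is orthogonal. Fix it, and let $K<G$ be the preimage of the orthogonal group. On $\g_\C$ we have an invariant bilinear form and a Hermitian product:
$$\langle x,y\rangle=\operatorname{tr}(xy),\qquad (x,y)=\operatorname{tr}(xy^*),\qquad |x|^2=(x,x).$$

For an $L$-stable subalgebra $\q\supset\fl$ we put $C(\q,L;V)=(\wedge^\bullet(\q/\fl)\otimes V)^L$, the sum over all degrees. We identify invariants of $L$ with coinvariants and use the Chevalley--Eilenberg homology differential. For the identification with Schwartz homology see \cite[Theorem 7.7]{CS}.

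\begin{definition}
A complex $(C,d)$ of Fr\'echet spaces \textbf{splits} if $dhd=d$ for some continuous linear operator $h$.
\end{definition}

One may replace $h$ by its component of degree $1$. The operators $dh$ and $1-hd$ are continuous projections onto the boundaries and onto the cycles. So a split complex is admissible, and it is the topological direct sum of its homology and a contractible complex.

\subsection{Casselman--Wallach representations}

A \textbf{Casselman--Wallach representation} is a smooth Fr\'echet representation of moderate growth whose $(\g,K)$-module is admissible of finite length. Finite dimensional representations are of this type. So are completed exterior tensor products of such representations. Let $P_0$ be a minimal parabolic subgroup of the identity component $G^0$.

\begin{theorem}[Casselman, Wallach]\label{emb}
Every Casselman--Wallach representation of $G$ is isomorphic to a closed subrepresentation of $C^\infty(G/P_0,\mathcal W)$, for some $G$-equivariant vector bundle $\mathcal W$ of finite rank.
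\end{theorem}

For connected $G$ this combines the subrepresentation theorem with the globalization theorem; see \cite[\S4.2 and \S11.6]{Wal} and \cite{Cas}. In general, first embed $\pi$ into $\operatorname{Ind}_{G^0}^G\pi$.

\subsection{Invariant theory}

Let $\bH\subset GL(V)$ be a complex reductive group. Its polynomial invariants are finitely generated and separate closed orbits. The stabilizer of a point with closed orbit is reductive (Matsushima). See \cite{PV} for these facts.

\begin{theorem}[Kempf--Ness \cite{KN}]\label{KN}
Suppose that $V$ is a Hermitian space and $\bH$ is stable under taking adjoints. Call $v\in V$ \textbf{minimal} if $(Zv,v)=0$ for all $Z\in\operatorname{Lie}\bH$. Then the orbit of a minimal vector is closed. Any two minimal vectors in one orbit differ by a unitary element of $\bH$.
\end{theorem}

\subsection{G\aa rding inequality for kernels}

Let $X$ be a compact manifold with a smooth positive density and a Hermitian vector bundle. Our pseudo-differential operators are classical, of integer order. We identify a smoothing operator $T$ with its kernel, so that the Hilbert--Schmidt product is the $L^2$ product on $X\times X$. Let $\|T\|_{(r)}$ be the Sobolev norm on $X\times X$. Principal symbols of positive order are extended by zero to the zero section.

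\begin{lemma}\label{Gard}
Let $\ell>0$ be even and let $S(T)=\sum x_iTy_i$ be a finite sum. Assume that each of $x_i,y_i$ is either the identity or a pseudo-differential operator of positive order, and that their orders add up to $\ell$. Assume that
$$\sum\operatorname{symb}(x_i)(\zeta)\otimes\operatorname{symb}(y_i)(\zeta')^{\top}$$
is positive definite whenever $\zeta,\zeta'\in T^*X$ are not both zero. Then there are $c,c'>0$ with
$$\re(ST,T)\ge c\|T\|_{(\ell/2)}^2-c'\|T\|_{(0)}^2.$$
This remains true if we add to $S$ terms $xTy$ whose two orders are non-negative with sum less than $\ell$.
\end{lemma}

\begin{proof}
On kernels, $T\mapsto xTy$ is the operator $(x\otimes1)(1\otimes y^\top)$. By \cite[\S5]{AS}, if $x$ has order $n>0$, then $x\otimes 1$ is a limit of pseudo-differential operators of order $n$ on $X\times X$. The convergence holds in all operator norms $H^r\to H^{r-n}$, $r\in\mathbb Z$, and the symbols converge uniformly on the cosphere bundle to the symbol of $x$. So $S$ is a limit of operators of order $\ell$ whose symbols have real part uniformly bounded below by a positive constant. Apply the usual G\aa rding inequality to a close enough approximation. The additional terms contribute $O(\|T\|^2_{((\ell-1)/2)})$, which is absorbed by interpolation.
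\end{proof}

\subsection{Hilbert scales}

\begin{definition}
A \textbf{scale} is a sequence of Hilbert spaces $E^{s_0}\supset E^{s_0+1}\supset\cdots$, $s_0\ge0$, with continuous inclusions, such that
\begin{itemize}
\item the Fr\'echet space $E=\bigcap E^s$ is dense in each $E^s$;
\item for some $\nu$, all the inclusions $E^{s+\nu}\to E^s$ are Hilbert--Schmidt.
\end{itemize}
An operator on $E$ has \textbf{order at most $m$} if it extends to bounded maps $E^{s+m}\to E^s$ for all $s$. We denote by $W_{s,t}$ the Hilbert space of Hilbert--Schmidt operators $E^t\to E^s$.
\end{definition}

We regard all the $W_{s,t}$ as spaces of maps $E\to E^{s_0}$. They grow when $s$ decreases or $t$ increases. We will use the Mittag-Leffler theorem in the following form \cite[II, \S3.5]{Bou}.

\begin{theorem}\label{ML}
Let $A_1\leftarrow A_2\leftarrow\cdots$ be continuous maps of complete metric spaces, with dense images. Then the image of $\varprojlim A_n$ is dense in each $A_n$.
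\end{theorem}

\section{A criterion for splitting}\label{Crit}

Fix a scale and integers $m\ge1$, $\kappa\ge2$, $s_1\ge s_0+m$. A pair of integers $(s,t)$ is \textbf{allowed} if $s\ge s_1$ and $t\ge\kappa s$.

\begin{definition}
An \textbf{elementary operator} is a finite sum $\E(T)=\sum x_iTy_i$ whose \textbf{coefficients} $x_i,y_i$ are operators on $E$ of order at most $m$. It is \textbf{good} at an allowed pair $(s,t)$ if the following hold for all large real $\lambda$.
\begin{itemize}
\item[(G1)] $\E+\lambda$ is injective on $W_{s,t}$.
\item[(G2)] There is a compact operator $R_\lambda$ on $W_{s,t}$ with $(\E+\lambda)R_\lambda=1$. It maps $W_{s,t}$ boundedly into $W_{s+1,t}\cap W_{s,t-1}$.
\item[(G3)] $\lambda R_\lambda\to1$ strongly on $W_{s,t}$ as $\lambda\to\infty$.
\end{itemize}
\end{definition}

Suppose that $\E$ is good at two pairs and one of the two spaces contains the other. Then by (G1) the two operators $R_\lambda$ agree on the smaller space.

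\begin{theorem}\label{crit}
Let $\delta$ be a continuous operator on $E$. Suppose that for every finite set $I$ of allowed pairs there is an elementary operator $\E$ such that
\begin{itemize}
\item[(i)] $\E$ is good at every pair in $I$;
\item[(ii)] the coefficients of $\E$ commute with $\delta$;
\item[(iii)] $\E(\delta)=\delta k\delta$ for some operator $k$ of order at most $m$.
\end{itemize}
Then $\delta h\delta=\delta$ for some continuous operator $h$ on $E$. Moreover, $h$ is bounded from $E^{\kappa s}$ to $E^s$ for all large $s$.
\end{theorem}

The proof rests on the following lemma.

\begin{lemma}\label{Riesz}
Let $\Theta:W\to W'$ be a bounded map of Banach spaces. Let $A,A'$ be compact operators on $W,W'$ with $\Theta A=A'\Theta$. If $y\in\overline{\Theta W}$ and $(1-A')y\in\Theta W$, then $y\in\Theta W$.
\end{lemma}

\begin{proof}[Proof of the lemma]
For large $p$ we have $W=W_0\oplus W_1$, where $W_0=\ker(1-A)^p$ is finite dimensional and $1-A$ is invertible on the closed subspace $W_1=(1-A)^pW$. Similarly $W'=W_0'\oplus W_1'$, and $\Theta$ respects these decompositions. Write $y=y_0+y_1$. Then $y_0\in\overline{\Theta W_0}=\Theta W_0$. Also $(1-A')y_1=\Theta x$ with $x\in W_1$, so $y_1=\Theta(1-A)^{-1}x$.
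\end{proof}

\begin{proof}[Proof of the theorem]
Choose $s_2\ge s_1+m+\nu$ such that $\delta$ extends to a bounded map $E^{s_2-m}\to E^{s_1}$. For $n\ge s_2$ put
$$X_n=\bigcap_{s=s_2}^nW_{s,\kappa s},\qquad A_n=\{h\in X_n\mid \delta h\delta=\delta\}.$$
The Banach space $X_n$ contains all operators of order at most $m$, and $A_n$ is closed in it. By Theorem \ref{ML} it suffices to show that $A_{s_2}$ is not empty and that $A_{n+1}$ is dense in $A_n$.

Step 1. Intertwining relations.

Fix $n$. Put $W=W_{s_2,\kappa n}\supset X_n$ and $W'=W_{s_1,t}$. Here $t$ is so large that $(s_1,t)$ is allowed, $\delta\in W'$, and $\delta$ is bounded from $E^t$ to $E^{\kappa n}$. Then $\Theta(T)=\delta T\delta$ is a bounded map $W\to W'$.

Take $\E$ as in the hypothesis, good at the pairs that define $W$, $W'$ and $X_n$. Its coefficients commute with $\delta$ on $E^{s_2}$ by continuity. So $\E(\delta T\delta)=\delta\E(T)\delta$ for $T\in W$. By (G1) for $W'$, and by (iii),
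\begin{equation}\label{int}
\Theta R_\lambda=R_\lambda\Theta,\qquad \delta-\lambda R_\lambda\delta=\Theta(R_\lambda k).
\end{equation}

Step 2. $A_{s_2}$ is not empty.

Take $n=s_2$, so that $W=X_n$. The space $\Theta W$ contains the rank one operators $\delta x\otimes(\phi\circ\delta)$ for $x\in E$ and $\phi\in(E^{\kappa n})^*$. Their closed span in $W'$ consists of all Hilbert--Schmidt operators that take values in $\overline{\delta E}$ and vanish on $\ker(\delta|_{E^t})$. Hence $\delta\in\overline{\Theta W}$. By \eqref{int} and Lemma \ref{Riesz}, applied to $\lambda R_\lambda$, we get $\delta\in\Theta W$.

Step 3. $A_{n+1}$ is dense in $A_n$.

For $h\in A_n$ put $h_\lambda=R_\lambda(\lambda h+k)$. By \eqref{int}, $\Theta h_\lambda=\delta$. By (G2), $h_\lambda\in X_n\cap W_{n+1,\kappa n}\subset X_{n+1}$. By (G3), $h_\lambda\to h$ in $X_n$.
\end{proof}

\section{Splitting theorem for Casselman--Wallach representations}\label{Split}

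Let $L<H<G$ be as in section \ref{Prel}. Let $z\in\h$ be an $H$-invariant element with real eigenvalues. It is a symmetric matrix, since it commutes with its transpose. Let $\m$ be its centralizer in $\g$, let $\n$ be the sum of the positive eigenspaces of $\ad z$, and let $\q=\h\oplus\n$. The main case is $z=0$, in which $\m=\g$ and $\q=\h$.

\begin{theorem}\label{main}
For every Casselman--Wallach representation $\pi$ of $G$, the complex $C=C(\q,L;\pi)$ splits.
\end{theorem}

\subsection{Symbols}\label{Symb}

Put $X=G/P_0$ and embed $\pi$ into $C^\infty(X,\mathcal W)$ by Theorem \ref{emb}. We may assume $\dim X>0$, since otherwise $\pi$ is finite dimensional. Fix a $K$-invariant density on $X$ and a $K$-invariant metric on $\mathcal W$.

An element $Y\in\g$ acts by a first order differential operator with scalar symbol $i\langle\xi,Y\rangle$. Here $\xi\in\g$ is the image of the covector under the moment map. This map identifies each cotangent space with a $K$-conjugate of the nilradical of $\operatorname{Lie}P_0$. So its image $\cN$ is a closed cone of nilpotent elements. We write scalar symbols as functions of $\xi$.

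Let $Z_1,Z_2,\dots$ be an orthonormal basis of the orthogonal complement of $\fl$ in $\q$. Let $F$ be the exterior algebra of this complement, with the operators $\varepsilon_j$ of multiplication by $Z_j$ and the dual contractions $\iota_j$. Then $C=(F\otimes\pi)^L$ is a closed subspace of $C^\infty(X,F\otimes\mathcal W)$. Up to an overall sign,
$$d=\sum_j\iota_j\otimes Z_j+d_0\otimes 1,\qquad d_0\in\operatorname{End}F.$$
We extend $d$ by this formula to all of $C^\infty(X,F\otimes\mathcal W)$. The relation $d^2=0$ will be used only on $C$.

Let $\Lambda=(1-2\sum Y_j^2)^{1/2}$, where $Y_j$ is an orthonormal basis of $\operatorname{Lie}K$, acting on sections of $\mathcal W$ and trivially on $F$. By \cite{See}, $\Lambda^s$ is a pseudo-differential operator. Its symbol is $|\xi|^s$, because $\langle\xi,\xi\rangle=0$ on $\cN$. The spectral projections of $\Lambda$ are sums of $K$-isotypic projections, so they preserve $\pi$ and $C$. Hence the completions $C^s$ of $C$ in the norms $\|\Lambda^sv\|_{L^2}$, $s\ge0$, form a scale with intersection $C$. Moreover $C^0$ has an orthonormal basis $e_i\in C$ with $\Lambda e_i=\lambda_ie_i$, $\lambda_i\ge1$.

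For $\xi\ne0$ and a smooth function $q$ on $\g\setminus0$ put
$$\gamma(Y,\xi)=\frac{([Y,\xi],\xi)}{|\xi|^2},\qquad \gamma_q(\xi)=\gamma(\nabla q(\xi),\xi),$$
where the gradient is taken with respect to $\langle\,,\rangle$. Up to sign, $\gamma_q$ is the derivative of $\log|\xi|$ along the Hamiltonian vector field of $q$. If $q$ is homogeneous of degree $n$, then $\gamma_q$ is homogeneous of degree $n-1$.

\begin{lemma}\label{conj}
Let $x$ be a pseudo-differential operator of order $n$ with real scalar symbol $q(\xi)$. Write $\Lambda^sx\Lambda^{-s}=x'_s+ix''_s$ with $x'_s,x''_s$ symmetric. Then $x_s'$ has symbol $q$. The operator $x_s''$ has order $n-1$ and symbol $-s\gamma_q+r_x$, where the matrix symbol $r_x$ does not depend on $s$.
\end{lemma}

\begin{proof}
Symbols are $G$-equivariant, so $[Y,\Lambda^s]$ has symbol $-s|\xi|^s\gamma(Y,\xi)$. Thus $\Lambda^sY\Lambda^{-s}-Y$ has symbol $s\gamma(Y,\xi)$. The commutator of two operators with scalar symbols is given in top order by the Poisson bracket. By the chain rule, $\Lambda^sx\Lambda^{-s}-x$ has order $n-1$ and symbol $-is\gamma_q$. Take for $r_x$ the symbol of $x_0''$.
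\end{proof}

Let $\cP$ be the algebra of real $H$-invariant polynomials on $\m$. We view them as polynomials on $\g$ through the orthogonal projection. Fix homogeneous generators $f_1,\dots,f_r$ of $\cP$ of positive degrees.

For homogeneous $a\in\cP\subset S(\m)$, let $\hat a\in U(\m)^H$ be $(-i)^{\deg a}$ times the symmetrization of $a$. It acts on $F\otimes\pi=\wedge^\bullet(\h/\fl)\otimes(\wedge^\bullet\n\otimes\pi)$ through the natural action of $\m$ on $\wedge^\bullet\n\otimes\pi$. This action of $\hat a$ commutes with $H$ and with the differential of $\n$-homology. So $\hat a$ preserves $C$ and commutes with $d$. The same formula defines a differential operator on $X$, with scalar symbol $a(\xi)$.

\subsection{Hamiltonian flows of invariant polynomials}\label{Geom}

Consider the cone
$$\cM=\{\xi\in\cN\setminus0\mid \langle\xi,Z\rangle=\gamma(Z,\xi)=0\text{ for all }Z\in\q\}.$$
Outside $\cM$ we will get an estimate from the action of $\q$. On $\cM$ we will use the following.

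\begin{proposition}\label{geom}
\leavevmode
\begin{itemize}
\item[(i)] The polynomials $f_1,\dots,f_r$ have no common zero on $\cM$.
\item[(ii)] There are an integer $\ell>0$, divisible by all the numbers $2\deg f_i$, and finitely many homogeneous $a_j,b_j\in\cP$ of degrees at least $2$, such that $\deg a_j+\deg b_j=\ell+1$ and
$$\sum_jb_j\gamma_{a_j}>0\quad\text{on }\cM.$$
\end{itemize}
\end{proposition}

\begin{proof}
Step 1. Proof of (i).

Let $\xi\in\cM$. Since $\langle\xi,\n\rangle=0$, we have $\xi=\sum_{c\ge0}\xi_c$ with $[z,\xi_c]=c\xi_c$. The equation $\gamma(z,\xi)=0$ reads $\sum c|\xi_c|^2=0$. So $\xi\in\m$.

Let $\bH$ be the Zariski closure of the image of $H$ in $GL(\m_\C)$. It is stable under adjoints and preserves the bracket and the form $\langle\,,\rangle$. Its Lie algebra is $\ad\h_\C$, because a semi-algebraic set has the same dimension as its Zariski closure. Thus $\xi$ is a minimal vector. By Theorem \ref{KN} its orbit is closed, so invariants separate it from $0$.

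Step 2. Construction of the $a_j$.

Choose a common multiple $e$ of the degrees of the $f_i$ such that the Veronese subalgebra $\bigoplus_n\cP_{en}$ is generated by $\cP_e$. This is possible for any finitely generated graded algebra. Let $\Gamma=\bH\times\mu_{2e}$, where the roots of unity act by scalars.

Fix $\xi\in\cM$. The orbit $O=\Gamma\xi$ is closed and does not contain $0$, and the stabilizer $\Gamma_\xi$ is reductive. By the Jacobson--Morozov theorem there is $Y\in\g$ with $[Y,\xi]=\xi$. Its projection to $\m$ has the same property. Let $\Gamma$ act on $Y\in\m_\C$ through the factor $\bH$ only. The non-empty affine space $\{Y\in\m_\C\mid[Y,\xi]=\xi\}$ is then stable under $\Gamma_\xi$. Since $\Gamma_\xi$ is reductive, this space contains a fixed point $Y$. For $Z\in\h_\C$ we have
$$\langle Y,[Z,\xi]\rangle=\langle[\xi,Y],Z\rangle=-\langle\xi,Z\rangle=0.$$
Therefore $\zeta g\xi\mapsto\langle gY,\cdot\rangle$, for $(g,\zeta)\in\Gamma$, is a well defined algebraic section of the conormal bundle of $O$. Pull-back by $(g,\zeta)$ multiplies this section by $\zeta$.

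Since $O$ is smooth and closed, the section is the differential of a polynomial $a$ that vanishes on $O$. Multiply $a$ by a polynomial that equals $1$ on $O$ and vanishes to second order at $0$. Then project to the $\Gamma$-isotypic component of the character $\zeta$. Neither operation changes the differential along $O$. So we may assume that the homogeneous components of $a$ are $\bH$-invariant, with degrees of the form $2en+1$, $n\ge1$.

Now $\nabla a(\xi)=Y$, so $\gamma_a(\xi)=1$. Hence the real or imaginary part $a'$ of some homogeneous component has $\gamma_{a'}(\xi)\neq0$. The set $\cM_1$ of unit vectors in $\cM$ is compact. We thus get finitely many homogeneous $a_j\in\cP$, of degrees $2en_j+1$ with $n_j\ge1$, such that the functions $\gamma_{a_j}$ have no common zero on $\cM$.

Step 3. Construction of the $b_j$.

Let $c=(c_0,\dots,c_N)$ be a basis of $\cP_e$. By (i) it defines a continuous map $\psi:\cM_1\to\R\mathbb P^N$. We claim that each $\gamma_{a_j}$ is constant on the fibers of $\psi$.

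Suppose $\psi(\xi')=\psi(\xi)$. Then $c(\xi')=c(\zeta\xi)$ for some $\zeta\in\C^\times$ with $\zeta^e$ real. The $c_i$ generate the invariants of $\bH\times\mu_e$, and both $\xi'$ and $\zeta\xi$ are minimal. After multiplying $\zeta$ by an element of $\mu_e$, Theorem \ref{KN} gives $\xi'=u\zeta\xi$ with $u\in\bH$ unitary. Then $|\zeta|=1$, so $\zeta^{2e}=1$, and
$$\gamma_{a_j}(\xi')=\zeta^{2en_j}\gamma_{a_j}(\xi)=\gamma_{a_j}(\xi).$$

So $\gamma_{a_j}|_{\cM_1}$ comes from a continuous function on the compact set $\psi(\cM_1)$. By the Stone--Weierstrass theorem it is a uniform limit of functions $Q_j(c)/|c|^{2p}$, where $Q_j$ is a real homogeneous polynomial of degree $2p>0$. Choose the approximations, with a common $p$, so close that
$$\sum_j|c|^{-2n_j}\,\frac{Q_j(c)}{|c|^{2p}}\,\gamma_{a_j}>0\quad\text{on }\cM_1.$$
Put $n=\max n_j$, $b_j=Q_j(c)|c|^{2(n-n_j)}$ and $\ell=2e(p+n)$. If $\cM$ is empty, take no $a_j,b_j$ and $\ell=2e$.
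\end{proof}

\subsection{Construction of good operators}\label{Est}

Fix $\ell,a_j,b_j$ as in Proposition \ref{geom} and put $m=\ell+1$. The operators
$$k_1=\sum_j\varepsilon_j\otimes\Lambda^\ell(\Lambda Z_j\Lambda^{-1}-Z_j),\qquad k_2=-\sum_j\varepsilon_j\otimes\Lambda^{\ell-2}Z_j$$
have orders $\ell$ and $\ell-1$. They preserve $F\otimes\pi$ and commute with $L$, so they preserve $C$. Put
$$P_1=dk_1+k_1d,\qquad P_2=dk_2+k_2d-\Lambda^{\ell-2}\sum_jU_j^2.$$
Here $U_j$ is an orthonormal basis of $\fl$, acting diagonally on $F$ and on sections of $\mathcal W$. The last term vanishes on $C$. So $P_1$ and $P_2$ preserve $C$ and commute with $d$ there.

The operator $P_1$ has order $\ell+1$ and symbol $ip_1$. The operator $P_2$ has order $\ell$ and symbol $p_2$. These symbols are scalar:
$$p_1=|\xi|^\ell\sum_j\gamma(Z_j,\xi)\langle\xi,Z_j\rangle,\qquad
p_2=|\xi|^{\ell-2}\Big(\sum_j\langle\xi,Z_j\rangle^2+\sum_j\langle\xi,U_j\rangle^2\Big).$$
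Thus $p_2\ge0$, with zero set $\q^\perp=\{\xi\mid\langle\xi,\q\rangle=0\}$. On this set
\begin{equation}\label{gp}
\gamma_{p_1}(\xi)=|\xi|^\ell\sum_j\gamma(Z_j,\xi)^2\ge0.
\end{equation}
Since $\gamma(U_j,\cdot)=0$, the non-zero points of $\cN\cap\q^\perp$ at which \eqref{gp} vanishes are exactly the points of $\cM$.

For $\alpha,\beta>0$ define an elementary operator on the scale $C^s$ by
\begin{equation}\label{defE}
\begin{split}
\E(T)={}&\alpha(P_1T+TP_1)+i\sum_j(T\hat a_j-\hat a_jT)\hat b_j\\
&+\beta\Big(P_2T+TP_2+\sum_{j=1}^r(\ad\hat f_j)^{\ell/\deg f_j}\,T\Big).
\end{split}
\end{equation}
Its coefficients commute with $d$, and
\begin{equation}\label{Ed}
\E(d)=d\,(2\alpha k_1+2\beta k_2)\,d.
\end{equation}

\begin{proposition}\label{good}
There are $\alpha,\kappa,s_1$ with the following property. For every finite set $I$ of allowed pairs there is $\beta$ such that $\E$ is good at every pair in $I$.
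\end{proposition}

\begin{proof}
Step 1. The symbol of the symmetric part.

The norm in $W_{s,t}$ is the Hilbert--Schmidt norm of $\Lambda^sT\Lambda^{-t}$. Under this substitution $T\mapsto xTy$ becomes $T\mapsto(x_s'+ix_s'')T(y_t'+iy_t'')$. Left and right multiplications by symmetric operators are symmetric and commute with each other. So the symmetric parts of $xTy$ and of $-ixTy$ are
$$x_s'Ty_t'-x_s''Ty_t''\qquad\text{and}\qquad x_s''Ty_t'+x_s'Ty_t''.$$
Apply this to \eqref{defE}, viewed as an operator on smooth kernels on $X\times X$. By Lemma \ref{conj} its symmetric part has the form considered in Lemma \ref{Gard}, with total order $\ell$. The factors coming from $\hat a_j$ and $\hat b_j$ have positive order because their degrees are at least $2$.

Write $\xi$ for the left variable and $\eta$ for the right one. The symbol of the symmetric part is $su+tv+\beta w+\rho$, where
\begin{align*}
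u&=\alpha\gamma_{p_1}(\xi)-\sum_j\gamma_{a_j}(\xi)b_j(\eta),\\
v&=\alpha\gamma_{p_1}(\eta)+\sum_jb_j(\eta)\gamma_{a_j}(\eta)+\sum_j\big(a_j(\eta)-a_j(\xi)\big)\gamma_{b_j}(\eta),\\
w&=p_2(\xi)+p_2(\eta)+\sum_j\big(f_j(\xi)-f_j(\eta)\big)^{\ell/\deg f_j}.
\end{align*}
The functions $u,v,w$ are continuous on the compact set
$$\Omega=\{(\xi,\eta)\in\cN\times\cN\mid|\xi|+|\eta|=1\},$$
and $w\ge0$. The Hermitian matrix $\rho$ collects the terms $r_x$ of Lemma \ref{conj}. Over $\Omega$ its norm is at most a constant $\rho_0$, which depends on $\alpha$ but not on $s,t,\beta$.

Step 2. Choice of the constants.

We use the following remark three times. Let $\phi,\chi$ be continuous functions on a compact space, with $\chi\ge0$ and $\phi>0$ on the zero set of $\chi$. Then $\phi+N\chi>0$ for all large $N$.

First, by \eqref{gp} and Proposition \ref{geom}(ii), we can fix $\alpha$ such that $\alpha\gamma_{p_1}+\sum b_j\gamma_{a_j}>0$ at all non-zero points of $\cN\cap\q^\perp$.

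Let $\Sigma\subset\Omega$ be the zero set of $w$. On $\Sigma$ we have $\xi,\eta\in\q^\perp$ and $a(\xi)=a(\eta)$ for all $a\in\cP$. So $v\ge0$ on $\Sigma$, and $v$ vanishes there only if $\eta=0$. In that case $\xi\neq0$ and all the $f_j$ vanish at $\xi$. By Proposition \ref{geom}(i), $\xi\notin\cM$, and so $u=\alpha\gamma_{p_1}(\xi)>0$. Hence we can fix an integer $\kappa\ge2$ and $\epsilon>0$ with $u+\kappa v\ge\epsilon$ on $\Sigma$.

Fix $s_1>m$ with $\epsilon(s_1-m)>\rho_0$. If $s\ge s_1-m$ and $t\ge\kappa s$, then $su+tv>\rho_0$ on $\Sigma$.

Finally, given $I$, let $I'$ consist of the pairs $(s,t)$ and $(s-m,t+m)$ for $(s,t)\in I$. Choose $\beta$ such that $su+tv+\beta w>\rho_0$ on $\Omega$ for all $(s,t)\in I'$. For these pairs the symbol is positive definite.

Step 3. The estimate.

Write operators as matrices in the basis $e_i$. Let $W^r_{s,t}$ be the Hilbert space with norm
$$\|T\|_{s,t,r}^2=\sum_{i,j}\lambda_i^{2s}\lambda_j^{-2t}(\lambda_i^2+\lambda_j^2)^r|T_{ij}|^2.$$
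Then $W^0_{s,t}=W_{s,t}$, and $\E:W^m_{s,t}\to W_{s,t}$ is bounded. A finite matrix $T$ is a smooth kernel on $X\times X$, and $\|T\|_{s,t,r}$ is equivalent to $\|\Lambda^sT\Lambda^{-t}\|_{(r)}$. The product $(\E T,T)_{s,t}$ involves only matrix entries of the coefficients between the vectors $e_i$. So it is the same on $C$ and on $X\times X$. Lemma \ref{Gard} now gives $c,\Lambda_0>0$ such that
\begin{equation}\label{est}
\re((\E+\lambda)T,T)_{s,t}\ge c\|T\|_{s,t,\ell/2}^2+(\lambda-\Lambda_0)\|T\|_{s,t,0}^2,\qquad(s,t)\in I'.
\end{equation}
This holds for finite matrices, and by density for all $T\in W^m_{s,t}$.

Step 4. The resolvent.

Let $(s,t)\in I$ and $\lambda>\Lambda_0$. Since $W_{s,t}\subset W^m_{s-m,t+m}$, the estimate at $(s-m,t+m)$ gives (G1).

Let $U\in W_{s,t}$, and let $\Pi_n$ be the truncation of matrices to $i,j\le n$. By \eqref{est}, the finite linear system $\Pi_n(\E+\lambda)T_n=\Pi_nU$ has a solution $T_n=\Pi_nT_n$, and these solutions are bounded in $W^{\ell/2}_{s,t}$. A weak limit point $T$ satisfies $(\E+\lambda)T=U$. It is unique by (G1), and we put $R_\lambda U=T$.

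By \eqref{est}, $R_\lambda$ is bounded from $W_{s,t}$ to $W^{\ell/2}_{s,t}$. The latter space embeds compactly into $W_{s,t}$ and continuously into $W_{s+1,t}\cap W_{s,t-1}$. This proves (G2).

By \eqref{est} again, $\|R_\lambda\|\le(\lambda-\Lambda_0)^{-1}$ on $W_{s,t}$. For a finite matrix $U$ we get $\lambda R_\lambda U-U=-R_\lambda\E U\to0$. Finite matrices are dense, so (G3) follows.
\end{proof}

\subsection{Proofs of the splitting and Hausdorffness theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{good} and \eqref{Ed}, Theorem \ref{crit} applies to the scale $C^s$ and $\delta=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{main}, with $z=0$, to the diagonal subgroup $H<G\times H$ and the representation $\pi\ctp\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{P}]
Put $V=\pi\ctp\sigma$ and $C=C(\q,L;V)$, and let $\cH$ be the homology of $C$. The element $z$ acts on $C$ by a chain map, through its actions on $\q$ and on $\pi$.

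View $V$ as a $\g$-module through the first factor. It is annihilated by an ideal of finite codimension in the center $Z(\g)$ of $U(\g)$. By the Casselman--Osborne lemma \cite{CO}, $Z(\g)$ acts on $H_*(\n,V)$ through the Harish-Chandra homomorphism to $Z(\m)$, and $Z(\m)$ is finite over the image. So a non-zero polynomial in $z$ annihilates $H_*(\n,V)$. The complex $C$ is the total complex of a bounded double complex whose columns have homology $(\wedge^j(\h/\fl)\otimes H_*(\n,V))^L$. Hence $p(z)\cH=0$ for some non-zero polynomial $p$.

Let $A=\exp(\R z)$. Let $V_0=\C[\tau]/(p)$ be the representation of $A$ on which $z$ acts by $-\tau$. Apply Theorem \ref{main} to the group $G\times H\times A$, its subgroup $\{(ga,g,a)\mid g\in H,\ a\in A\}$, the element $(z,0,z)$ and the representation $\pi\ctp\sigma\otimes V_0$. The complex $C'$ in that theorem is the cone of the chain map $z-\tau$ on $C\otimes V_0$. So this cone has Hausdorff homology.

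By the long exact sequence, the continuous map $x\mapsto x\otimes1$ induces an injection of
$$\cH=\cH/p(z)\cH\cong(\cH\otimes V_0)/(z-\tau)(\cH\otimes V_0)$$
into the homology of $C'$. A space that injects continuously into a Hausdorff space is Hausdorff.
\end{proof}

\section{Casselman--Wallach theorem for homologies}\label{CW}

We now prove Theorem \ref{B}, by applying Theorem \ref{crit} to the homology itself. Keep the notation of section \ref{Split}, with $z=0$. Put $Z=\ker d$, $B=dC$ and $\cH=Z/B$. For $s>s_1$, let $Z^s$ be the kernel of $d$ in $C^s$, let $B^s$ be the closure of $B$ in $C^s$, and let $\cH^s=Z^s/B^s$.

The operator $\E$ commutes with $T\mapsto dT$ and with $T\mapsto Td$. By (G1) so does $R_\lambda$, provided that $\E$ is also good at a pair whose space contains all the operators involved. In each argument below only finitely many pairs occur, and we choose $\E$ good at all of them.

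\begin{lemma}\label{scale}
The spaces $\cH^s$, $s>s_1$, form a scale with intersection $\cH$.
\end{lemma}

\begin{proof}
We may assume $C\ne0$. Fix $s>s_1$, choose $t$ large, and put
$$J_\lambda x=\lambda R_\lambda(x\otimes e_1^*)\,e_1.$$
For $r=s-1,s,s+1$, the operator $J_\lambda$ is bounded from $C^r$ to $C^{r+1}$ and tends strongly to $1$ on $C^r$. It commutes with $d$ on $C^s$.

It follows that $Z^{s+1}$ is dense in $Z^s$. By Theorem \ref{ML}, $Z$ is dense in $Z^s$. Further, $J_\lambda B\subset dC^{s+2}\subset B^{s+1}$, so $J_\lambda B^s\subset B^{s+1}$. Letting $\lambda\to\infty$ we get $B^s\cap C^{s+1}=B^{s+1}$. So $\cH^{s+1}\to\cH^s$ is injective. The Hilbert--Schmidt condition is inherited from $C^s$.

The map $\cH\to\bigcap\cH^s$ is injective because $B$ is closed in $C$, by Theorem \ref{main}. It is surjective by Theorem \ref{ML}, applied to cosets of the spaces $B^s$. By the open mapping theorem it is a topological isomorphism.
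\end{proof}

Let $\overline W_{s,t}$ be the Hilbert--Schmidt spaces of this scale. We define allowed pairs for it by $s>s_1+m$ and $t\ge\kappa s$. The coefficients of $\E$ act on $\cH$, so $\E$ induces an elementary operator $\overline\E$ on this scale.

\begin{lemma}\label{goodH}
For every finite set of allowed pairs there is $\beta$ such that $\overline\E$ is good at all of them.
\end{lemma}

\begin{proof}
Put
$$D_{s,t}=\{T\in W_{s,t}\mid dT=Td=0\},\qquad N_{s,t}=\{T\in W_{s,t}\mid TZ^t\subset B^s\}.$$
Then $\overline W_{s,t}=D_{s,t}/(D_{s,t}\cap N_{s,t})$, and the quotient map intertwines $\E$ with $\overline\E$. The operator $R_\lambda$ preserves $D_{s,t}$.

The space $N_{s,t}$ is the closure of the set of operators $dU+U'd$ with $U,U'$ finite matrices. We have $R_\lambda(dU+U'd)=d(R_\lambda U)+(R_\lambda U')d$, and this lies in $N_{s,t}$ by (G2). So $R_\lambda$ preserves $N_{s,t}$. It therefore descends to $\overline W_{s,t}$, where it satisfies (G2) and (G3).

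To check (G1), let the class of $T\in D_{s,t}$ be annihilated by $\overline\E+\lambda$. Then $U=(\E+\lambda)T\in D_{s-m,t+m}$ has zero class. Hence so does $T=R_\lambda U$, in $\overline W_{s-m,t+m}$. By Lemma \ref{scale} this space contains $\overline W_{s,t}$, so the class of $T$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Replace $\pi$ by $\pi\oplus\pi'$ and extend the maps by zero to the other summands and degrees. It is then enough to treat continuous $U(\g)^H$-linear endomorphisms $\phi$ of $\cH$.

The operators $P_1,P_2$ act on $\cH$ by zero, and the other coefficients in \eqref{defE} lie in $U(\g)^H$. So the coefficients of $\overline\E$ commute with $\phi$, and $\overline\E(\phi)=0$. By Lemma \ref{goodH} and Theorem \ref{crit}, $\phi h\phi=\phi$ for some continuous $h$. Then $\phi h$ is a continuous projection onto the image of $\phi$.

Now fix $s>s_1+m$. By continuity, $\phi\in\overline W_{s,t}$ for some $t\ge\kappa s$. If $\overline\E$ is good at $(s,t)$, then $\phi=\lambda R_\lambda\phi\in\overline W_{s,t-1}$. By descending induction on $t$, every $\phi$ lies in the single space $\overline W_{s,\kappa s}$. There all of them are fixed by one compact operator $\lambda R_\lambda$. So they form a finite dimensional space.
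\end{proof}

\section{Possible extensions and applications}\label{Appl}

We return to the cohomologies studied in \cite{AG10}. The following corollary puts no condition on the orbits.

\begin{corollary}
Let $H<G$ be reductive Nash groups, $P<G$ a parabolic subgroup, and $V$ a finite dimensional real Nash representation of $H$. Let $M=V\times G/P$, and let $E$ be the pull-back to $M$ of a $G$-equivariant Nash bundle on $G/P$. Let $\widetilde E$ be $E^*$ twisted by densities on $M$. Then the complex computing $H^*(\h,\G(M,E))$ is admissible, $H_i(\h,\Sc(M,\widetilde E))$ is a Fr\'echet space, and
$$H^i(\h,\G(M,E))\cong H_i(\h,\Sc(M,\widetilde E))^*.$$
In particular, a section $f\in\Sc(M,\widetilde E)$ that is annihilated by $\G(M,E)^\h$ can be written as $\sum Z_jf_j$. Here $Z_j$ is a basis of $\h$, and the Schwartz sections $f_j$ depend linearly and continuously on $f$.
\end{corollary}

\begin{proof}
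The Weil representation of $Mp(V\oplus V^*)$ on $\Sc(V)$ is a Casselman--Wallach representation. The double cover of $GL(V)$ acts in it by the natural action, up to a character. Smooth sections of a $G$-equivariant bundle on $G/P$ also form a Casselman--Wallach representation. Apply Theorem \ref{A} to the double cover of $H$ in $Mp(V\oplus V^*)\times G$, with $L$ trivial and $\sigma$ a suitable character. We find that $C(\h,1;\Sc(M,\widetilde E))$ splits. Its dual is the complex that computes $H^*(\h,\G(M,E))$.
\end{proof}

Theorem \ref{A} also shows that $H_i(\h,L;\pi\ctp\sigma)$ is a smooth Fr\'echet representation, of moderate growth, of the centralizer of $H$ in $G$. This applies, for example, to homological theta lifts for exceptional dual pairs.

We leave three questions open. The first is whether the modules in Theorem \ref{B} have finite length with respect to closed submodules. The second is whether Theorem \ref{P} survives a twist by a non-trivial unitary character of $\n$. Such a twist destroys the symmetry under $z$, which our proof uses. The third is whether $h$, which we construct with bounds $C^{\kappa s}\to C^s$, can be chosen with a loss of derivatives independent of $s$.

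\appendix
\section{Proof of Theorem \ref{D}}\label{App}

We embed the classical small divisor example (see \cite{GW}) into a unipotent action. Let $\omega$ be a Liouville number. Use polar coordinates $(r_1,\theta_1,r_2,\theta_2)$ on $\R^4=\R^2\times\R^2$. Define a matrix $A$ and a vector field $R$ by
$$R=(Ax)\cdot\nabla_x=\partial_{\theta_1}+\omega\partial_{\theta_2}.$$

Step 1. The image of $R$ is not closed.

Choose distinct integer pairs $(p_n,q_n)$ with $|p_n|+|q_n|\ge2$, such that $\epsilon_n=p_n+\omega q_n$ satisfies $0<|\epsilon_n|\le(|p_n|+|q_n|)^{-n}$. Fix a non-zero $\phi\in C_c^\infty(\R_{>0}^2)$ and put
$$g=\phi(r_1,r_2)\sum_n\epsilon_ne^{i(p_n\theta_1+q_n\theta_2)}.$$
The series converges in $C_c^\infty(\R^4\setminus0)$, and its partial sums lie in $R\,C_c^\infty(\R^4\setminus0)$. If $g=Ru$ with $u$ smooth, then the Fourier coefficient of $u$ at $(p_n,q_n)$ is $-i\phi$ for every $n$. This is impossible, so $g\notin R\,\Sc(\R^4)$. This step also shows that Theorem \ref{A} fails for subalgebras of a compact torus that are not algebraic.

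Step 2. The group.

Let $\pi=\Sc(\R^4_x\times\R^4_y)$. Let $\fu$ be the real span of the operators
$$D=(Ay)\cdot\nabla_x,\qquad iy_jy_k,\qquad i(x_jy_k-x_ky_j).$$
The bracket of $D$ with an operator of the third kind is a combination of operators of the second kind, and all other brackets vanish. In the Weil representation, $\fu$ is a subalgebra of $\mathfrak{sp}_{16}(\R)$ consisting of nilpotent elements. So it is the Lie algebra of a unipotent subgroup $U$.

Step 3. The space $\fu\pi$ is not closed.

Fix $\chi\in C_c^\infty(\R^4)$ equal to $1$ near $0$. Define continuous maps $\Phi:\pi\to\Sc(\R^4)$ and $\Psi:C_c^\infty(\R^4\setminus0)\to\pi$ by
$$(\Phi f)(x)=\sum_jx_j\frac{\partial f}{\partial y_j}(x,0),\qquad(\Psi u)(x,y)=\chi(y)u(x)\frac{x\cdot y}{|x|^2}.$$
Then $\Phi\Psi=1$. The map $\Phi$ annihilates all multiples of $y_jy_k$ and of $x_jy_k-x_ky_j$, and $\Phi(Df)=R(f|_{y=0})$. So $\Phi(\fu\pi)\subset R\,\Sc(\R^4)$. By Step 1, $\Psi g\notin\fu\pi$.

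On the other hand, let $u\in C_c^\infty(\R^4\setminus0)$. Then
$$\Psi(Ru)-D(\chi(y)u(x))=\chi(y)\sum_jf_j(x)y_j,$$
where $f_j\in C_c^\infty(\R^4\setminus0)$ and $\sum f_jx_j=0$. The last relation gives
$$\sum_jf_jy_j=\sum_{j,k}\frac{f_jx_k}{|x|^2}\,(x_ky_j-x_jy_k).$$
Hence $\Psi(Ru)\in\fu\pi$. By Step 1, $\Psi g$ lies in the closure of $\fu\pi$. So $H_0(\fu,\pi)=\pi/\fu\pi$ is not Hausdorff. \qed

\end{document}
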